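\documentclass[a4paper,11pt]{amsart}
\usepackage{hyperref,latexsym,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Analytic integrals which are not polynomial]
{Analytically integrable geodesic flows on 2-torus without polynomial integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct real-analytic Riemannian metrics on the two-torus whose
geodesic flows have a non-constant real-analytic first integral on the
whole unit cotangent bundle, but no non-trivial integral which is
polynomial, or even rational, in momenta. Such metrics exist in every
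conformal class, arbitrarily close to the flat one. They can have
stable closed geodesics in any finite set of primitive homology
classes.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we compare two kinds of integrability of geodesic flows
on 2-torus: by integrals which are polynomial in momenta, and by
integrals which are real-analytic on an energy level. The first kind
is governed by the quasi-linear systems of Bialy and Mironov
\cite{BM1}, and most of the work on the classification of integrable
metrics is devoted to it. We show that it does not exhaust the second
kind. There are analytic metrics with a global analytic integral which
have no non-trivial polynomial integral of any degree. So even a
complete description of polynomial integrals would not classify the
analytically integrable metrics on the torus.

Let $\T^2=\R^2/\Gamma$, where $\Gamma$ is a lattice. We write a metric
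and its Hamiltonian in conformal coordinates:
$$
ds^2=e^{U(x)}(dx_1^2+dx_2^2),\qquad H=\tfrac12e^{-U(x)}(p_1^2+p_2^2).
$$
Put $n(t)=(\cos t,\sin t)$. The unit cotangent bundle $M=\{H=1/2\}$
consists of the covectors $e^{U/2}n(t)$, so that
$M=\T^2\times\R/2\pi\Z$. The geodesic flow on $M$ is the Reeb flow of
the form
\begin{equation}\label{lambda}
\lambda=e^{U(x)/2}\,n(t)\cdot dx .
\end{equation}
The flow is called \emph{analytically integrable} if it preserves a
non-constant real-analytic function $F$ on $M$. Extended by
homogeneity, $F$ is analytic outside the zero section, commutes with
$H$, and is independent of $H$ almost everywhere. Analytic integrals
on an energy level are the setting of the topological obstructions of
Kozlov and Taimanov \cite{Koz,Tai}, and of the recent work on
topological entropy \cite{CJ,LLZ}.

A \emph{polynomial integral} is an integral which is a homogeneous
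polynomial in momenta with $C^1$ coefficients. A \emph{rational
integral} is an integral which is a ratio of two such polynomials with
analytic coefficients. An integral is \emph{trivial} if it is constant
on $M$. If an integral is analytic at the zero section as well, then
the terms of its Taylor series in momenta are polynomial integrals.
This is the classical reason for studying polynomial integrals, but it
says nothing about integrals given on $M$.

The classical integrable metrics on the torus are:

1. metrics of revolution, $e^U=f(x_1)$, which have a linear integral;

2. Liouville metrics, $e^U=f(x_1)+g(x_2)$, which have a quadratic one.

Integrals of these two degrees are completely understood \cite{Kol}.
It was conjectured that integrals of higher degree give no new metrics
(see \cite{BKF}). Kozlov and Denisova \cite{KD} proved this when $e^U$
is a trigonometric polynomial. Bialy and Mironov \cite{BM1} reduced
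the general question to a semi-Hamiltonian system, and in \cite{BM2}
they analysed its elliptic region for degrees three and four. We do
not discuss this conjecture here. A broader folklore conjecture asserts
that every integrable metric on $\T^2$ is Liouville. Henheik \cite{He}
gives a survey and proves rigidity for deformations
$f(x_1)+g(x_2)+\varepsilon h(x)$ under additional assumptions. The
earlier work closest to ours is that of Corsi and Kaloshin \cite{CK}.
They adjust the conformal factor order by order so as to cancel
resonances, and obtain an analytic non-Liouville metric which is
integrable in an open part of $M$. Our integrals are defined and
analytic on all of $M$.

\begin{theorem}\label{one}
For every lattice $\Gamma$ there is a family of functions $U_s$ on
$\T^2$, real-analytic in $(x,s)$ and with $U_0=0$, such that for all
small $s>0$ the geodesic flow of $e^{U_s}(dx_1^2+dx_2^2)$ is
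analytically integrable, while all its polynomial and rational
integrals are trivial. Given finitely many primitive classes in
$H_1(\T^2,\Z)$, the family can be chosen so that each of them contains
an orbitally stable closed geodesic.
\end{theorem}

In particular the folklore conjecture fails for analytic metrics with
analytic integrals. For a more precise statement, consider angles
$\theta_1<\dots<\theta_N<\theta_1+2\pi$, numbered cyclically, and the
gaps $d_j=\theta_{j+1}-\theta_j$. We call this set of angles
\emph{admissible} if
\begin{itemize}
\item each $\tau_j=n(\theta_j)$ is parallel to a vector of $\Gamma$;
\item $N$ is divisible by $4$, and $\theta_{j+N/2}=\theta_j+\pi$;
\item $d_j>d_{j-1}+d_{j+1}$ for every even $j$.
\end{itemize}
The gaps with odd numbers are called \emph{short}, and the others
\emph{long}.

\begin{theorem}\label{two}
For every admissible set there is a family $U_s$, real-analytic in
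$(x,s)$ and with $U_0=0$, such that for all small $s>0$ the following
holds.

1. The geodesic flow is analytically integrable.

2. For each $j$ there is an orbitally stable closed geodesic in the
primitive homology class of direction $\tau_j$.

3. If $d_1/\pi$ is irrational, then all polynomial and rational
integrals are trivial.
\end{theorem}

The main idea is to prescribe the flow first and to recover the metric
from it. We glue a complex contact manifold from integrable pieces,
one resonant zone for each $\theta_j$ and one piece for all remaining
directions. Liouville's theorem then shows that its contact form is of
the type \eqref{lambda}. The recovery of a geometry from a family of
holomorphic curves is the twistor method, used for geodesics on
surfaces by Hitchin \cite{Hi}, LeBrun and Mason \cite{LM}, and Bohr
and Paternain \cite{BP}.

The difficulty is to make the integral analytic. An analytic integral
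takes the same values on the two sides of a resonant zone, and this
symmetry continues along the families of invariant tori. If the two
adjacent gaps are unequal, it matches a regular torus with the
separatrix of the next zone, where the action is singular. For a
hyperbolic orbit the singularity is $E\log E$, where $E$ is the energy
of the resonant pendulum. We use a special degenerate pendulum for
which the action is a convergent power series in $E^{2/3}$. Then $E^2$
is analytic both in $E$ and in the action.

In Section 2 we find this pendulum. In Sections 3 and 4 we construct
the action variables and the metric. The analytic integral is built in
Section 5, and in Section 6 we exclude polynomial and rational
integrals.

\section{The model potential}

We write $\av{\cdot}$ for the mean value over a period in $q$. Let
$\mathcal W$ be the ring of functions of $E>0$ which, for small $E$,
are convergent power series in $w=E^{2/3}$. It contains the analytic
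germs in $E^2=w^3$ and is preserved by $E\,d/dE$. It does not contain
$E$.

\begin{lemma}\label{model}
There exist real-analytic $2\pi$-periodic functions $V,\mu_2,\mu_3$
of $q$ with the following properties. The function $V\ge0$ has exactly
two critical points on the circle, a zero of order six and a maximum.
With $p=\sqrt{E+V(q)}$, the functions
$$
Y_1=\av{p},\qquad Y_2=E+\av{\mu_2p},\qquad Y_3=\av{p^3+\mu_3p}
$$
belong to $\mathcal W$.
\end{lemma}

\begin{proof}
Consider the loop $\gamma$ given by
$\xi=e^{i\phi}(1+2\cos2\phi)^{1/2}$, $|\phi|\le\pi/3$. It starts and
ends at $0$ and surrounds the interval $(0,\sqrt3)$. Put $z=\xi^2-1$
and $v=\xi^3/z$. On $\gamma$ we have
$$
z=2\cos\phi\;e^{3i\phi},\qquad
v=\frac{(4\cos^2\phi-1)^{3/2}}{2\cos\phi}.
$$
(This is the parametrization of the measure with moments
$\binom{3m/2}{m}$; compare \cite{MP}.) Thus $v$ is even in $\phi$,
$v'<0$ for $0<\phi<\pi/3$, and $v$ vanishes at the ends.

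Define $q\in[0,2\pi]$ by $dq=c\,v^{-1/2}d\phi$ with a suitable
constant $c>0$, and put $V(q)=v$. Let $e=\pi/3-|\phi|$. Near the ends,
$v/e^{3/2}$ is a non-vanishing analytic function of $e$. Hence, taking
$q$ modulo $2\pi$, the same is true of $|q|/e^{1/4}$. Therefore
$e/q^4$ and $V/q^6$ are non-vanishing analytic functions of $q^4$
near $q=0$. So $V$ is analytic, even and periodic, with the stated
critical points. Moreover, every even analytic function of
$\phi\in[-\pi/3,\pi/3]$ is an even analytic periodic function of $q$.

For $m=1,2$ and small $E>0$ put
$$
N_m(E)=\frac1{2\pi i}\int_\gamma\sqrt{1+E/v}\;\frac{dz}{z^m},
$$
with the positive root. On $\gamma$ the real part of $z^{-m}dz/d\phi$
is odd in $\phi$. Its imaginary part is even and analytic, and equals
$3$ for $m=1$. Consequently
$$
N_1=C\av{p},\qquad N_2=C\av{\kappa p},
$$
where $C>0$ is a constant and $\kappa(q)$ is even, analytic and
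periodic.

Now we shrink the contour. We have $1+E/v=(\xi^3+E\xi^2-E)/\xi^3$. The
cubic has one root inside $\gamma$, namely $\xi_0=E^{1/3}\eta_0(w)$,
where $\eta_0(w)$ is the root of $\eta^3+w\eta^2=1$ near $1$. The
other two roots lie in the left half-plane. So the integrand is
meromorphic inside $\gamma$ off the segment $[0,\xi_0]$, and its only
pole is $\xi=1$. At $\xi=0$ it is $O(|\xi|^{-1/2})$. Since
$\sqrt{1+E/v}=1+Ez/2+\dots$ near the pole, the residue is $1$ for
$m=1$ and $E/2$ for $m=2$. After the substitution $\xi=E^{1/3}\eta$,
the contribution of the segment becomes
$$
-\frac{2w}{\pi}\int_0^{\eta_0(w)}
\frac{\sqrt{1-w\eta^2-\eta^3}}{(w\eta^2-1)^m}\,\frac{d\eta}{\sqrt\eta}.
$$
Rescaling $\eta$ by $\eta_0(w)$ shows that this is analytic in $w$ at
$w=0$. Thus $N_1$ and $N_2-E/2$ belong to $\mathcal W$. This proves
the claim for $Y_1$, and for $Y_2$ with $\mu_2=-2C\kappa$.

Finally let $v_0=\max V$. The function
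$\av{V/p}=Y_1-2E\,dY_1/dE$ belongs to $\mathcal W$. Hence so does
$$
(E^2-v_0^2)\av{V/p}=\av{Vp^3}-2\av{V^2p}+\av{V(V^2-v_0^2)/p}.
$$
Write $V(V^2-v_0^2)=aV'$ and $V-\av V=b'$. Both $a$ and $b$ are
analytic and periodic, because $V'$ vanishes only where $V=0$ or
$V=v_0$. Since $\partial_qp=V'/(2p)$, integration by parts turns the
right-hand side into
$$
\av V\av{p^3}-\av{(\tfrac32bV'+2V^2+2a')\,p}.
$$
Dividing by $\av V>0$ we obtain $Y_3$.
\end{proof}

\section{Action variables}

Fix an admissible set. Let $j^*$ be the other end of the short gap at
$j$, so that $j^*=j+1$ for odd $j$ and $j^*=j-1$ for even $j$. Put
$j'=j+N/2$. Fix a small $\delta>0$ such that all $d_j$, and all
$d_j-d_{j-1}-d_{j+1}$ with $j$ even, exceed $60\delta$. On the
cylinder $\mathcal C=\C/2\pi\Z$ consider the discs
$$
D_j(a)=\{|\theta-\theta_j|<a\delta\}.
$$
From now on $s$ is a small complex parameter, and all constants may
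depend on $\delta$ and on the admissible set.

Define $\nu_j\in\R^2$ by $\nu_j\cdot\tau_j=0$ and
$\nu_j\cdot\tau_{j^*}=1$. In the zone $j$ we use the oblique
coordinates
$$
X=q\,\tau_{j^*}+y\,\tau_j,\qquad q=\nu_j\cdot X .
$$
Since $\tau_j$ is a rational direction, $\nu_j\cdot\Gamma=\ell_j\Z$
for some $\ell_j>0$. For $j\le N/2$ put $V_j(X)=V(2\pi q/\ell_j)$, and
transfer $\mu_2,\mu_3$ to the torus in the same way. In the zone $j'$
we use the same three functions on the torus as in the zone $j$. Choose
$\rho>0$ so that all of them are bounded and holomorphic for
$|\im X|<3\rho$. Within one zone we omit their index $j$.

Put
$$
E=p^2-s^2V,\quad P_0=1,\quad P_1=p,\quad P_2=E+s\mu_2p,\quad
P_3=p^3+s^2\mu_3p .
$$
A bounded holomorphic function $f$ on the disc $|u|<12\delta$ can be
written uniquely as $f(u)=\sum_{i=0}^3f_i(u^4)u^i$, with
$\sup|f_i|\le C\sup|f|$. We associate with it the functions
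\begin{equation}\label{R}
R[f](p,q)=\sum_{i=0}^3f_i(E^2)P_i,\qquad
\mathcal Af(u)=\av{R[f](u\sqrt{1+s^2V/u^2},q)} .
\end{equation}
The first is defined for $|E|<144\delta^2$. The second is its mean
over the curve $E=u^2$, for $\delta/2<|u|<12\delta$. On this curve
$P_i=u^i+O(s)$, and the coefficients $f_i(E^2)$ equal $f_i(u^4)$.
Hence
\begin{equation}\label{small}
|\mathcal Af-f|\le C|s|\sup|f|\qquad\text{for }\delta/2<|u|<12\delta .
\end{equation}

We shall use the following form of Cauchy's formula twice.

\begin{lemma}\label{cauchy}
Let $a\ge1$, and let $\Omega\subset D_j(20)$ be a domain containing
$D_j(a+2)$. For $J$ bounded and holomorphic on
$\Omega\setminus\overline{D_j(a)}$ put
$$
K_jJ(t)=\frac1{4\pi i}\oint J(t')\cot\frac{t-t'}2\,dt',\qquad
\Res J=\frac1{2\pi i}\oint J(t')\,dt',
$$
where the circle of integration surrounds $\overline{D_j(a)}$ and
leaves $t$ outside. Then $K_jJ$ is holomorphic on
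$\mathcal C\setminus\overline{D_j(a)}$, and $K_jJ-J$ extends
holomorphically to $\Omega$. The first function is bounded by
$C\sup|J|$ outside $D_j(a+1)$, and the second has the same bound on
$\Omega$. Moreover,
$$
K_jJ(\pm i\infty)=\mp\tfrac i2\Res J .
$$
\end{lemma}

\begin{proof}
The same integral over a circle which has $t$ inside equals
$K_jJ(t)-J(t)$. This gives the extension. For the first bound use the
circle of radius $(a+\frac12)\delta$. The second follows from the
first and the maximum principle. Finally, the cotangent tends to
$\mp i$ as $t\to\pm i\infty$.
\end{proof}

We also use a standard fact: a locally bounded map into a space of
bounded holomorphic functions is holomorphic if its value at each
point is holomorphic.

The next lemma constructs the vector of actions $k(\theta)$ of the
future invariant tori. For the flat metric it is $n(\theta)$.

\begin{lemma}\label{actions}
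For small $s$ there exist bounded holomorphic functions $g_j=O(s)$ on
$\mathcal C\setminus\overline{D_j(2)}$ and $f_j$ on $|u|<12\delta$,
numbers $h_j$, and holomorphic coordinates $u_j$ on $D_j(20)$, all
holomorphic in $s$, such that the vector
$k(\theta)=n(\theta)+\sum_j g_j(\theta)\nu_j$ satisfies
\begin{equation}\label{match}
k\cdot\tau_j=h_j-\tfrac12u_j^2,\qquad
k\cdot\tau_{j^*}=(\mathcal Af_j)(u_j)
\end{equation}
for $\theta\in D_j(20)\setminus\overline{D_j(2)}$ with
$|u_j(\theta)|<12\delta$. At $s=0$,
\begin{equation}\label{zero}
h_j=1,\qquad u_j=(-1)^{j+1}\,2\sin\frac{\theta-\theta_j}2,\qquad
f_j(u_j)=\cos(\theta-\theta_{j^*}).
\end{equation}
For real $s$ these functions are real at real points. Moreover
$k(\theta+\pi)=-k(\theta)$, $u_{j'}(\theta+\pi)=u_j(\theta)$,
$h_{j'}=h_j$ and $f_{j'}=f_j$.
\end{lemma}

\begin{proof}
Consider the Banach space of collections $(g,f)=(g_j,f_j)_j$ of
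bounded holomorphic functions on the stated domains, and let $g$ be
small. The function $k\cdot\tau_j$ does not involve $g_j$. So it is
holomorphic on $D_j(30)$ and close to $\cos(\theta-\theta_j)$. It has
a single critical point there, which is non-degenerate. Let $h_j$ be
the critical value. Define $u_j$ by the first equation in
\eqref{match}, taking the branch close to that in \eqref{zero}. Both
$h_j$ and $u_j$ are holomorphic in $g$.

Apply Lemma \ref{cauchy} with $a=1$, $\Omega=\{|u_j|<12\delta\}$ and
$J_j=(\mathcal Af_j-f_j)\circ u_j$. Put
$$
\tilde g_j=K_jJ_j,\qquad
\tilde f_j=\big[(k\cdot\tau_{j^*}-g_j)+(K_jJ_j-J_j)\big]\circ u_j^{-1}.
$$
Both terms in the square brackets are holomorphic on $\Omega$; for the
first this follows from $\nu_j\cdot\tau_{j^*}=1$. By \eqref{small} and
Lemma \ref{cauchy}, $(s,g,f)\mapsto(\tilde g,\tilde f)$ is a
holomorphic map into the same Banach space. At $s=0$ we have $J_j=0$.
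Then $\tilde g=0$, and $\tilde f$ depends only on $g$. So at $s=0$ the
map has the fixed point given by $g=0$ and \eqref{zero}, and its
derivative there is nilpotent. The implicit function theorem gives a
locally unique fixed point, holomorphic in $s$.

At the fixed point $K_jJ_j=g_j$. Hence
$f_j\circ u_j=k\cdot\tau_{j^*}-J_j$, which is the second equation in
\eqref{match}. The map commutes with complex conjugation and with the
substitution $\theta\mapsto\theta+\pi$, $j\mapsto j'$. The last
assertions follow by uniqueness, since $\nu_{j'}=-\nu_j$.
\end{proof}

\section{Gluing. Construction of the metric}

Put $R_j=R[f_j]$. For $|\im X|<2\rho$ consider the holomorphic
$\Gamma$-periodic forms
\begin{equation}\label{forms}
\alpha_0=k(\theta)\cdot dX,\qquad
\alpha_j=R_j(p,q)\,dq+(h_j-\tfrac12E)\,dy .
\end{equation}
In $\alpha_0$ the variable $\theta$ lies outside all the discs
$\overline{D_j(2)}$. The form $\alpha_j$ is considered in the
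variables $(\varphi,X)$, where $\varphi\in D_j(11)$ and
$p=u_j(\varphi)$.

\begin{lemma}\label{glue}
For $\varphi\in D_j(11)\setminus\overline{D_j(3)}$ and $|\im X|<2\rho$
there is a holomorphic map
$G_j(\varphi,X)=(\varphi,X)+\Delta_j(\varphi,X)$ such that
$G_j^*\alpha_0=\alpha_j$. Its first component $\theta$ satisfies
$u_j(\theta)^2=E$. The map $\Delta_j$ is $\Gamma$-periodic in $X$,
holomorphic in $s$, and of size $O(s)$. It is real for real arguments,
and $\Delta_{j'}(\varphi+\pi,X)=\Delta_j(\varphi,X)$. Its first
component is
\begin{equation}\label{shift}
\Delta_j^\theta=-\frac{s^2V_j(X)}{2\sin(\varphi-\theta_j)}+O(s^3).
\end{equation}
\end{lemma}

\begin{proof}
Define $\theta$ by $u_j(\theta)=p\sqrt{1-s^2V/p^2}$. This gives
\eqref{shift}, because
$u_ju_j'=-k'\cdot\tau_j=\sin(\varphi-\theta_j)+O(s)$ at the point
$\varphi$. Use $(\theta,X)$ as coordinates. By \eqref{match},
$$
\alpha_j=k(\theta)\cdot dX+(R_j-\av{R_j})\,dq ,
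$$
where the mean is taken at fixed $\theta$. The difference
$R_j-\av{R_j}$ is $O(s)$. Let $W(\theta,q)$ be its primitive in $q$
with zero mean. Then $W$ is periodic, and $W$ and $W_\theta$ are
$O(s)$. Since $\det(k,k')=1+O(s)$, there is a unique vector
$Y(\theta,q)=O(s)$ with
$$
k\cdot Y=W,\qquad k'\cdot Y=W_\theta .
$$
Put $G_j=(\theta,X+Y)$. Then
$$
G_j^*\alpha_0=k\cdot dX+d(k\cdot Y)-k'\cdot Y\,d\theta
=k\cdot dX+W_q\,dq=\alpha_j .
$$
Under $\theta\mapsto\theta+\pi$, $j\mapsto j'$, each of $k$, $q$ and
$W$ changes sign, so $Y$ is unchanged. Reality is clear.
\end{proof}

\begin{lemma}\label{metric}
For small $s$ and $|\im x|<\rho$ there exist holomorphic maps
$\psi_j(x,t)=(t,x)+\xi_j(x,t)$, $j=0,\dots,N$, with the following
properties. The map $\psi_0$ is defined for $t$ outside all the discs
$\overline{D_j(5)}$, and $\psi_j$ for $t\in D_j(10)$. The $\xi_j$ are
$\Gamma$-periodic in $x$ and uniformly $O(s)$. On the overlaps
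$\psi_0=G_j\circ\psi_j$, and for all $j$
$$
\psi_j^*\alpha_j=e^{U_s(x)/2}\,n(t)\cdot dx .
$$
Here $U_s$ is $\Gamma$-periodic and holomorphic in $(x,s)$, and
\begin{equation}\label{leading}
U_s=s^2\sum_{j=1}^{N/2}V_j+O(s^3).
\end{equation}
For real $s,x,t$ the maps $\psi_j$ and the function $U_s$ are real.
\end{lemma}

\begin{proof}
Consider the Banach space of collections $(\xi_1,\dots,\xi_N)$ of
bounded holomorphic maps into $\C^3$, periodic in $x$, on the stated
domains. For a small collection put
$$
J_j=\Delta_j\big((t,x)+\xi_j\big)\quad\text{on }
D_j(10)\setminus\overline{D_j(4)},\qquad
\xi_0=\sum_{j=1}^NK_jJ_j+(0,c(x)).
$$
Write $\xi_0=(\xi^\theta,\xi^1,\xi^2)$. The vector $c(x)\in\C^2$ is
determined by the conditions
\begin{equation}\label{norm}
(\xi^1+i\xi^2)|_{t=+i\infty}=0,\qquad
(\xi^1-i\xi^2)|_{t=-i\infty}=0 .
\end{equation}
By Lemma \ref{cauchy}, $\tilde\xi_j=\xi_0-J_j$ extends to $D_j(10)$,
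and $\xi_0$ and $\tilde\xi_j$ are $O(s)$. The map
$(\xi_j)\mapsto(\tilde\xi_j)$ is holomorphic and vanishes at $s=0$. So
it has a unique small fixed point, holomorphic in $s$. The equation
$\xi_0=\xi_j+J_j$ means precisely that $\psi_0=G_j\circ\psi_j$. By
uniqueness the solution is real, and $\xi_0(x,t+\pi)=\xi_0(x,t)$.

By Lemma \ref{glue} the forms $\psi_j^*\alpha_j$ agree on the
overlaps. They define one holomorphic form
$$
\lambda=A(x,t)\cdot dx+B(x,t)\,dt
$$
for \emph{all} $t\in\mathcal C$. It changes sign under
$t\mapsto t+\pi$, because $k$ does.

Near the ends of the cylinder, $\lambda=k(\theta)\cdot dX$ with
$\theta=t+\xi^\theta$ and $X=x+(\xi^1,\xi^2)$. Being bounded, $\xi_0$
is a holomorphic function of $e^{\pm it}$ at the end $t=\pm i\infty$.
Hence $\partial_tX=O(e^{-|\im t|})$. Also $k=n+O(1)=O(e^{|\im t|})$.
Therefore $B$ is bounded in $t$ and $A=O(e^{|\im t|})$. By Liouville's
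theorem and the change of sign,
$$
B=0,\qquad A\cdot dx=e^{-it}\omega_++e^{it}\omega_-
$$
for some forms $\omega_\pm$ depending only on $x$. To find them, write
$$
2\,n(\theta)\cdot dX=e^{-i\theta}d(X_1+iX_2)+e^{i\theta}d(X_1-iX_2)
$$
and let $t\to\pm i\infty$. Put $U_s=-\sum_j\Res J_j^\theta$, so that
$\xi^\theta(\pm i\infty)=\pm\frac i2U_s$. By \eqref{norm},
$$
\omega_\pm=\tfrac12e^{U_s/2}\,d(x_1\pm ix_2).
$$
Thus $\lambda=e^{U_s/2}n(t)\cdot dx$. Finally, \eqref{shift} and
$\xi_j=O(s)$ give $\Res J_j^\theta=-s^2V_j(x)/2+O(s^3)$. Together with
$V_{j'}=V_j$ this proves \eqref{leading}.
\end{proof}

From now on $s>0$ is small and the metric is $e^{U_s}(dx_1^2+dx_2^2)$.
The manifold $M$ is covered by the open sets
$$
M_0=\{|t-\theta_j|>6\delta\text{ for all }j\},\qquad
M_j=\{|t-\theta_j|<9\delta\}.
$$
By Cauchy's estimates, $\psi_0$ and $\psi_j$ are $C^1$-close to the
identity on slightly larger sets. So they are real-analytic
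coordinates, $(\theta,X)$ on $M_0$ and $(p,q,y)$ on $M_j$. In these
coordinates the geodesic flow is the Reeb flow of the forms
\eqref{forms}.

If a contact form $\alpha$ is preserved by a vector field $Z$, then
$\alpha(Z)$ is an integral of its Reeb flow. Applying this to
translations, we see that the flow preserves $\theta$ on $M_0$ and $E$
on $M_j$. On the overlap, $E=u_j(\theta)^2$. On a torus
$\{\theta=\mathrm{const}\}$ the flow is linear, with velocity
orthogonal to $k'(\theta)$.

\section{The analytic integral}

In this Section we prove parts 1 and 2 of Theorem \ref{two}. For part
2, note that $E=p^2-s^2V$ attains its minimum over $M_j$ exactly on the
circle $\{p=0,\ V=\max V\}$. This circle is therefore an orbitally
stable closed trajectory. It lies in the primitive homology class of
direction $\tau_j$.

For part 1 we organize the invariant tori into arcs. For each gap take
the interval $\theta_j+5\delta<\theta<\theta_{j+1}-5\delta$. Attach to
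it two copies $B_j$, $B_{j+1}$ of the interval $0\le E<100\delta^2$,
using the maps $E=u_j(\theta)^2$ and $E=u_{j+1}(\theta)^2$ near its
ends. The result is a compact real-analytic interval, which we call a
short or a long \emph{arc} according to the gap. Its interior points
label invariant tori. Its two ends, where $E=0$, label separatrices.
The interval $B_j$ occurs in two arcs. By the choice of the sign in
\eqref{zero}, it corresponds to $p>0$ in the short arc and to $p<0$ in
the long one.

Consider the action $I_j=k\cdot\tau_j$. By \eqref{match} it continues
analytically to both copies of $B_j$ as
\begin{equation}\label{near}
I_j=h_j-\tfrac12E .
\end{equation}
On the short arc it also continues to $B_{j^*}$. There, for $E>0$,
formulas \eqref{match} and \eqref{R} give
\begin{equation}\label{far}
I_j=\av{R_{j^*}(\sqrt{E+s^2V},q)}
=\sum_{i=0}^3f_{j^*,i}(E^2)\,s^i\,Y_i(E/s^2),
\end{equation}
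where $Y_0=1$ and $Y_1,Y_2,Y_3$ are the functions of Lemma
\ref{model}. Hence \eqref{far} is a convergent power series in
$w=E^{2/3}$ near $E=0$. This is the purpose of the whole construction.

\begin{lemma}\label{fold}
Let $S$ and $L$ be the short and the long arc with the end $j$. There
is a homeomorphism $\sigma_j$ of $S$ onto an end segment of $L$ such
that $I_j\circ\sigma_j=I_j$. It is the identity on $B_j$ and an
analytic diffeomorphism on the interior of $S$. It sends the end $j^*$
to an interior point of $L$, and near this end it extends to an
analytic diffeomorphism in the coordinate $w=E^{2/3}$. The segments
obtained at the two ends of a long arc are disjoint.
\end{lemma}

\begin{proof}
Let $d=|\theta_j-\theta_{j^*}|$, so that $60\delta<d<\pi/2$. We first
check that $I_j$ has non-zero derivative in the interior of $S$. On
$B_j$ this follows from \eqref{near}. On the middle interval,
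$dI_j/d\theta=-\sin(\theta-\theta_j)+O(s)\ne0$. On $B_{j^*}$, by
\eqref{zero},
$$
R_{j^*}(p,q)=\cos\big(d-2\arcsin(p/2)\big)+O(s)
$$
in the $C^1$-norm for $|p|\le11\delta$. Hence
$\partial_pR_{j^*}\ge c>0$ there, and
$$
\frac{dI_j}{dE}=\Big\langle\frac{\partial_pR_{j^*}}{2p}\Big\rangle
\ge\frac c2\,\av{(E+s^2V)^{-1/2}}>0 .
$$
The last mean tends to infinity as $E\to0$. Therefore the coefficient
of $w$ in the series \eqref{far} is not zero.

So $I_j$ decreases along $S$ from $h_j$ to the value $\cos d+O(s)$. On
$L$, consider the segment from the end $j$ to the point with
$|\theta-\theta_j|=d+\delta$. By the first two computations above,
$I_j$ has non-zero derivative on it, and decreases from $h_j$ to the
smaller value $\cos(d+\delta)+O(s)$. Thus
$\sigma_j=(I_j|_L)^{-1}\circ I_j|_S$, with $I_j|_L$ restricted to this
segment, has the required properties. The two segments in one long arc
are disjoint because $d_i>d_{i-1}+d_{i+1}+60\delta$ for even $i$.
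\end{proof}

Now take the interiors of all the long arcs. For every short arc $S$
with ends $j,j^*$, and every interior point $a$ of $S$, identify
$\sigma_j(a)$ with $\sigma_{j^*}(a)$. This glues an open end segment
of one long arc to an open end segment of the next. The missing
endpoint of each of the two arcs is matched with an interior point of
the other. The result is a real-analytic circle $\Sigma$.

Every arc, short or long, maps continuously to $\Sigma$, and the map
is analytic in the interior. The two copies of $B_j$ map to $\Sigma$
in the same way, since $\sigma_j$ is the identity on $B_j$. Let
$m_j\in\Sigma$ be the image of the point $E=0$ of $B_j$. It is the
image of the end $j$ under $\sigma_{j^*}$, an interior point of a long
arc. The points $m_1,\dots,m_N$ are distinct. By Lemma \ref{fold},
applied to $j^*$, there is an analytic coordinate $w_j$ on $\Sigma$,
centred at $m_j$, in which the map $B_j\to\Sigma$ reads $w_j=E^{2/3}$
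for small $E$.

We change the analytic structure of $\Sigma$ at the points $m_j$ by
declaring $w_j^3$ to be the local coordinate. This is legitimate,
because $w\mapsto w^3$ is a homeomorphism and an analytic
diffeomorphism away from $0$. We obtain a new real-analytic circle
$\Sigma'$, and the identity map $\Sigma\to\Sigma'$ is analytic. Every
real-analytic manifold has an analytic embedding in a Euclidean space
\cite{Gr}. So we may choose a non-constant analytic function $\Phi$ on
$\Sigma'$.

Pull $\Phi$ back to the arcs. On the middle intervals we get an
analytic function of $\theta$, still denoted $\Phi(\theta)$. On both
copies of $B_j$ we get one and the same function of $E$. It is
analytic for $E>0$, and near $E=0$ it is an analytic function of
$w_j^3=E^2$. Hence it has the form $\Phi_j(E^2)$, where $\Phi_j$ is
analytic on $[0,10^4\delta^4)$, including $0$. Define
$$
F=\Phi(\theta)\quad\text{on }M_0,\qquad
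F=\Phi_j(E^2)\quad\text{on }M_j .
$$
The second formula makes sense on all of $M_j$, including the island
$\{E<0\}$, since $-s^2\max V\le E<100\delta^2$ there. The two formulas
agree on the overlaps. So $F$ is analytic on $M$ and invariant under
the flow. It is not constant: otherwise $\Phi$ would be constant on an
interval of the connected manifold $\Sigma'$. This proves part 1.

\section{Polynomial and rational integrals. Proof of Theorem 1.1}

Let us prove part 3 of Theorem \ref{two}. First we note that a
polynomial integral has analytic coefficients. On $M$ it is a finite
sum $\sum a_m(x)e^{imt}$. With $z=x_1+ix_2$, its invariance means
$$
\big(\partial_z-\tfrac m2U_z\big)a_m
+\big(\partial_{\bar z}+\tfrac{m+2}2U_{\bar z}\big)a_{m+2}=0 .
$$
By descending induction on $m$, each $a_m$ solves an elliptic equation
with analytic coefficients and analytic right-hand side, and so is
analytic.

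It is therefore enough to consider an integral $f=A/B$ on $M$, where
$A$ and $B\not\equiv0$ are trigonometric polynomials in $t$ with
analytic coefficients. Fix a real $x_0$ with $B(x_0,\cdot)\not\equiv0$.
Let $\Omega$ be the complement in $\mathcal C$ of the discs
$\overline{D_j(6)}$. The map $t\mapsto t+\xi^\theta(x_0,t)$ is $O(s)$-close
to the identity, and has a holomorphic inverse $t(\theta)$ on $\Omega$.
Put
$$
\Psi(\theta)=f(x_0,t(\theta)).
$$
This function is meromorphic on $\Omega$. At the two ends it is
meromorphic in $e^{\pm i\theta}$, because $t(\theta)-\theta$ is
bounded.

On $M_0$ we have $\det(k',k'')=1+O(s)\ne0$, so the direction of the
linear flow turns with $\theta$. For a dense set of $\theta$ the
trajectories are therefore dense in the torus. Hence $f$ depends only
on $\theta$ there, and $f=\Psi(\theta)$ on the real tori with
$|\theta-\theta_j|>7\delta$ for all $j$. By analyticity it suffices to
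show that $\Psi$ is constant.

In the zone $M_j$ the identity $df\wedge dE=0$ holds on an open set,
hence everywhere. Near a point with $p=0$ and $V'\ne0$ the functions
$(p,E,y)$ are coordinates, and $f$ is a function of $E$ alone. So
$f(-p,q,y)=f(p,q,y)$ near this point, and by analyticity for all
$|p|<8.5\,\delta$. It follows that
\begin{equation}\label{reflect}
\Psi(\sigma_j(\theta))=\Psi(\theta)
\end{equation}
for real $\theta$ with $7\delta<|\theta-\theta_j|<8\delta$. Here
$\sigma_j(\theta)$ is the point on the other side of $\theta_j$ with
the same value of $I_j=k\cdot\tau_j$.

Consider the connected region
$$
\{|\im\theta|>7\delta\}\cup\{7\delta<|\theta-\theta_j|<8\delta\}.
$$
On a neighbourhood of it, $I_j=\cos(\theta-\theta_j)+O(s)$ uniformly,
and $|\sin(\theta-\theta_j)|\ge c\,e^{|\im\theta|}$. So the equation
$I_j(\sigma_j(\theta))=I_j(\theta)$ has a holomorphic solution
$$
\sigma_j(\theta)=2\theta_j-\theta+O(se^{-|\im\theta|})
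$$
on the whole region, with values in $\Omega$. By analytic continuation
\eqref{reflect} holds near both ends of the cylinder. Hence near
$+i\infty$ the function $\Psi$ is invariant under
$$
\sigma_2\circ\sigma_1(\theta)=\theta+2d_1+o(1).
$$
Suppose that $\Psi$ is not constant. Then, after subtracting a
constant, $\Psi=c\,e^{im\theta}(1+o(1))$ as $\theta\to+i\infty$, with
$c\ne0$ and an integer $m\ne0$. The invariance gives $e^{2imd_1}=1$,
which is impossible if $d_1/\pi$ is irrational. Theorem \ref{two} is
proved.

\begin{proof}[Proof of Theorem \ref{one}]
Fix a lattice direction and a basis $e_1,e_2$ of $\Gamma$ with $e_1$
in this direction. The cotangent of the angle $d$ between $e_1$ and
$e_2+re_1$, $r\in\mathbb Q$, equals $a+br$, where $a,b$ do not depend
on $r$. So $e^{2id}$ lies in the finitely generated field
$\mathbb Q(a,b,i)$, which contains only finitely many roots of unity.
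Thus all but finitely many lattice directions make an angle with $e_1$
which is an irrational multiple of $\pi$.

Take the directions of the given homology classes, together with their
opposites; if none are given, take any one lattice direction and its
opposite. Next to each of them add a sufficiently close lattice
direction, symmetrically under $\theta\mapsto\theta+\pi$. We obtain an
admissible set, and we may arrange that $d_1/\pi$ is irrational. Now
apply Theorem \ref{two}. The opposite directions give the geodesics
with the reversed orientation, so all the given classes are covered.
\end{proof}

\begin{example}
Let $\Gamma=\Z^2$, and take the four directions $\pm(1,0)$, $\pm(2,1)$.
The short gap is $d_1=\arctan(1/2)<\pi/3$, so this set is admissible.
The number $e^{2id_1}=(3+4i)/5$ is not a root of unity. By
\eqref{leading} we obtain analytically integrable metrics with
$$
U_s=s^2\big(V(2\pi x_2)+V(2\pi(x_1-2x_2))\big)+O(s^3),
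$$
where $V$ is the function of Lemma \ref{model}. They have no
non-trivial polynomial or rational integrals.
\end{example}

\section{Concluding remarks}

1. The construction contains arbitrary functions. The functions
$V,\mu_2,\mu_3$ of Lemma \ref{model} are even. So the means
$Y_1,Y_2,Y_3$ do not change if $q$ is replaced by a coordinate
$\tilde q$ with $d\tilde q=(1+\beta(q))\,dq$, where $\beta$ is odd,
analytic and periodic, and $|\beta|<1$. Evenness is not used after
Section 2. Thus $\beta$ can be chosen freely for each pair of opposite
directions, and by \eqref{leading} it affects the metric at order
$s^2$.

2. The Riemann invariants of \cite{BM1} survive in our examples,
although there is no polynomial behind them. On each fibre of $M_j$
the function $E$ has exactly one critical point $t_j(x)$. Since $E$ is
an integral, its critical value $r_j(x)$ satisfies
$n(t_j(x))\cdot\nabla r_j=0$.

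3. By the Maupertuis principle, the natural system with potential
$-e^{U_s}/2$ on the flat torus has an analytic integral on the zero
energy level, and has no non-trivial polynomial integral on this level.

4. Our integrals are not Morse--Bott functions. They are degenerate at
the closed geodesics over the zeros of $V_j$, and the proof depends on
this degeneracy. We do not know whether an analytic metric on $\T^2$
with an analytic Morse--Bott integral must have a non-trivial
polynomial integral.

\end{document}
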